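# Every closed irreducible 3-manifold has infinitely many topologically minimal Heegaard surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bachman asked whether every 3-manifold has a topologically minimal Heegaard splitting. We show that a closed orientable 3-manifold has one if and only if it is irreducible, and that it then has such splittings of arbitrarily large genus. This is a topological analogue of Yau's conjecture on minimal surfaces. The proof is a Lusternik–Schnirelmann argument with genus in place of area.

## 1. Introduction

Throughout, $M$ is a closed, connected, orientable 3-manifold. The *disk complex* $\Gamma(S)$ of a closed two-sided surface $S\subset M$ has a vertex for each isotopy class of essential circle in $S$ that bounds a compressing disk. Classes with disjoint representatives span a simplex. Following Bachman [Ba], $S$ is *topologically minimal* if $\Gamma(S)$ is empty or not contractible. Its *index* is $0$ in the first case, and otherwise is the least $n$ with $\pi_{n-1}\Gamma(S)$ nontrivial.

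Bachman uses disks rather than their boundaries as vertices. For a Heegaard surface the two complexes are homotopy equivalent, since under the map taking a disk to its boundary the preimage of each simplex is a simplex.

Indices $0$, $1$ and $2$ give the incompressible, strongly irreducible and critical surfaces. Beyond index one, topological minimality has mostly been verified on specially constructed examples. Rodman's critical bridge spheres [Ro], the starting point of this paper, are of this kind, as are the examples in [Le2, PR]. The general existence problem is Question 5.2 of [Ba]:

> Does every manifold have a topologically minimal Heegaard splitting?

The best previous results known to me are these.

* Irreducible non-Haken manifolds have a strongly irreducible splitting (Casson–Gordon [CG]). Certain special Haken manifolds have such splittings of unbounded genus; see [MSS].
* Surfaces of every index occur in suitably constructed manifolds (Bachman–Johnson [BJ]), and high index occurs in hyperbolic ones (Campisi–Rathbun [CR]).
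* A neighborhood of an incompressible surface contains topologically minimal surfaces of unbounded genus (Lee [Le1]). These are not Heegaard surfaces of a closed ambient manifold.
* The Heegaard surfaces of $S^3$ of genus at least two are topologically minimal (Appel–Gabai, unpublished, and Campisi–Torres [CT]). Their disk complexes feature in Iguchi's proof of Powell's conjecture [Ig].
* Heegaard surfaces of Haken manifolds can have contractible disk complex; see [E].

**Theorem A.** *Let $M$ be a closed, connected, orientable 3-manifold.*

1. *If $M$ is irreducible, it has topologically minimal Heegaard surfaces of arbitrarily large genus.*
2. *If $M$ is reducible, it has no topologically minimal Heegaard surface.*

Part 2 is a variant of an argument of Bachman. The new content is part 1. For a general Haken manifold even the existence of one such surface is new. Part 1 is the topological counterpart of Yau's conjecture that every closed Riemannian 3-manifold contains infinitely many minimal surfaces, proved by Marques–Neves [MN] and Song [So].

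An irreducible non-Haken manifold has only finitely many irreducible Heegaard splittings up to isotopy [Li]. By the Reidemeister–Singer theorem it therefore has just one Heegaard surface of each large genus. This gives the following.

**Corollary.** *In a closed orientable irreducible non-Haken manifold, every Heegaard surface has infinitely many topologically minimal stabilizations.*

The proof does not identify which genera occur, and it does not compute the indices.

### Outline

Let $M\ne S^3$ be irreducible. We build a complex $X_g$ of co-oriented surfaces of total genus at most $g$, with a free involution reversing co-orientations. Call a map *odd* if it commutes with the involutions. For a space $A$ with involution, let $\gamma(A)$ be the least $n$ such that every compact invariant subset has an odd map to $\mathbb R^n\setminus 0$. An odd map $A\to A'$ gives $\gamma(A)\le\gamma(A')$, and $\gamma(S^k)=k+1$ by the Borsuk–Ulam theorem.

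Fix a simplicial triangulation of $M$ with $t$ tetrahedra. Let $\mathcal G$ be the set of genera of topologically minimal Heegaard surfaces of $M$.

**Theorem B.** *There are finite numbers $m$ and $\beta(h)$, independent of $g$, such that*
$$\gamma(X_g)\le g+2m+\sum_{h\in\mathcal G,\ h\le g}\beta(h).$$

**Theorem C.** *For every $k\ge 1$ there is an odd map $S^k\to X_g$ with $g=\lfloor 3k/4\rfloor+t$.*

*Proof of Theorem A(1).* If $\mathcal G$ were finite, Theorems B and C would give $k+1\le 3k/4+\text{const}$ for all $k$, which is absurd. For $M=S^3$, the disk complex in genus $g\ge2$ contains a sphere that is homologically nontrivial in the whole curve complex [BBM; CT, §3.2]. ∎

Comparing growth rates of multiparameter sweepouts is modeled on work of Gromov, Guth [Gu] and Marques–Neves [MN]. The complex $X_g$ is a relative of Johnson's complex of surfaces [Jo] and of the spaces of bounded genus surfaces in [CLW].

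## 2. A criterion for contractibility

A *colored surface* is a closed smooth surface $S\subset M$, possibly empty or disconnected, with a coloring of $M\setminus S$ by $+$ and $-$ that changes across every component. It is co-oriented toward $+$, and $-S$ has the colors reversed. Its *genus* is the sum of the genera of its components.

A loop or connected surface is *trivial* if its fundamental group has trivial image in $\pi_1M$. An *incompressible surface* is closed, connected, two-sided, $\pi_1$-injective, and not a sphere.

The next proof combines Bachman's shrinking isotopies [Ba] with Hatcher's use of parallel levels [Ha].

**Lemma 2.1.** *Let $S$ be a colored surface without sphere components in the interior of a compact 3-manifold $N\subset M$. Suppose every vertex of $\Gamma(S)$ has a compressing disk in $N$. Let $E\times[0,1]\subset N$ be a family of parallel properly embedded disks or spheres. Suppose that whenever $S'$ is isotopic to $S$ in $\operatorname{int}N$ and transverse to a level $E\times z$, some circle of $S'\cap(E\times z)$ is essential in $S'$. Then $\Gamma(S)$ is contractible.*

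*Proof.* Among the intersection circles essential in $S'$, take one innermost in the level. It bounds a disk whose interior meets $S'$ only in inessential circles. So it is null-homotopic on one side of $S'$, and by Dehn's lemma it bounds a compressing disk. In particular $\Gamma(S)\neq\emptyset$.

Let $K\subset\Gamma(S)$ be a finite subcomplex. Represent its vertices $v$ by circles $a_v$ bounding compressing disks $D_v\subset\operatorname{int}N$, with adjacent vertices having disjoint disks. Geodesics and least area disks [MY] do this.

Choose isotopies $\varphi^v_s$, $0\le s\le1$, supported near $D_v$, which shrink $D_v$ into a tiny ball by time $1/2$ and are stationary afterward. Adjacent vertices have disjoint supports. After replacing the interval of levels by a subinterval, we may assume all the tiny balls miss $E\times[0,1]$.

Let $\mathcal K$ be the space of vectors $s=(s_v)$, with $s_v\in[0,1]$, whose support is empty or a simplex of $K$. It is a cone with base $\mathcal K_1=\{\max s_v=1\}\cong K$. Put $\Phi_s=\prod_v\varphi^v_{s_v}$.

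Cover $\mathcal K$ by finitely many contractible open sets $O_i$, each with a level $E\times z_i$ transverse to $\Phi_s(S)$ for all $s\in O_i$. Choose a compressible circle $b_i(s)\subset S$, continuous in $s\in O_i$, that $\Phi_s$ maps into this level. For fixed $s$ these circles are pairwise equal or disjoint. A partition of unity therefore gives a map
$$f=\sum_i\rho_i[b_i]\colon\mathcal K\to\Gamma(S).$$

Each $b_i(s)$ misses $a_v$ whenever $s_v\ge1/2$. So $f|\mathcal K_1$ is linearly homotopic to the map with barycentric coordinates proportional to $\max(0,2s_v-1)$. That map is homotopic to the inclusion of $K$. Hence every finite subcomplex is null-homotopic in $\Gamma(S)$. ∎

*Proof of Theorem A(2).* Take $N=M$, and let $E$ be a sphere bounding no ball. If $E$ met a Heegaard surface only in inessential circles, it could be isotoped into a handlebody and would bound a ball. Lemma 2.1 applies. ∎

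**From now on $M$ is irreducible and is not $S^3$.** The following is a version of results in [Ba, §4].

**Proposition 2.2.** *Let $S\ne\emptyset$ be a colored surface with no trivial component. If $\Gamma(S)$ is not contractible, then $S$ is a connected Heegaard surface, or $M\setminus S$ contains an incompressible surface of $M$.*

*Proof.* The complementary regions of $S$ are irreducible, since a ball contains no component of $S$. Let $N$ be the union of their characteristic compression bodies [Bo], obtained by compressing $S$ maximally into each region and filling spheres with balls. Every vertex of $\Gamma(S)$ has a compressing disk in $N$. The boundary $\partial N$ has no sphere components and has no compressing disk outside $N$.

If $\partial N=\emptyset$, then $S$ is a connected Heegaard surface. If $\partial N$ is nonempty and has no compressing disk in $N$, its components are incompressible in $M$.

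Otherwise let $E\subset N$ compress $\partial N$. Suppose some $S'$ isotopic to $S$ in $N$ met $E$ only in circles inessential in $S'$. Then $\partial E$ would be null-homotopic in one of the compression bodies into which $S'$ cuts $N$. But the negative boundary of a compression body is $\pi_1$-injective. So Lemma 2.1 applies, and $\Gamma(S)$ is contractible. ∎

## 3. The complex of surfaces

### 3.1 Deleting trivial components

The group $\pi_1M$ is nontrivial, freely indecomposable, and not $\mathbb Z$. Suppose every component of a closed two-sided surface is trivial. Then $\pi_1M$ acts with trivial edge stabilizers on the tree dual to its preimage in the universal cover. So it fixes a unique vertex, and all other vertex stabilizers are trivial. Hence:

(∗) *Exactly one complementary region contains nontrivial loops.*

In particular, a trivial connected surface separates $M$, and one side, its *inside*, contains no nontrivial loop.

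For a colored surface $S$, form $S^*$ by deleting each trivial component and reversing the colors inside it. This preserves the colors of nontrivial loops in $M\setminus S$ and the co-orientations of the remaining components.

### 3.2 States and cuts

Let $R\subset M$ be an embedded co-oriented surface of finite type without boundary, possibly noncompact. A *core* $R^\circ$ is a compact subsurface whose complement consists of annular ends. A *completion* of $R^\circ$ is a colored surface that contains $R^\circ$, induces its co-orientation, and is obtained from it by attaching disks.

A *state* is one of the following:

* one of two symbols $\emptyset_+$, $\emptyset_-$, standing for $M$ with a single color;
* a nonempty $R$ as above, with no trivial component, whose cores have completions.

States are actual subsets of $M$, not isotopy classes. Reversing colors is a free involution on them.

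**Lemma 3.1.** *The space of completions of a core of a state is weakly contractible.*

*Proof.* The exterior of $R^\circ$ is irreducible. In a compact orientable irreducible 3-manifold, the space of properly embedded disks with a given boundary is weakly contractible if nonempty [Ha, Theorem 1 and Step 2 of its proof]. Apply this one disk at a time. ∎

Any two cores are ambient isotopic. So the isotopy class of the completion depends only on $R$, and we define the genus of $R$ and the complex $\Gamma(R)$ through it.

A circle in $R$ is *cuttable* if, in a completion of a core containing it, it is inessential or bounds a compressing disk. Let $\sigma$ be a finite set of disjoint cuttable circles. Choose a completion $S$ containing $\sigma$, and disjoint disks bounded by $\sigma$ with interiors off $S$. Surger $S$ along these disks to get $S_\sigma$.

Define $R/\sigma$ to be the union of the nontrivial components of $R\setminus\sigma$. If there are any, this is a state with completion $(S_\sigma)^*$. If there are none, put $R/\sigma=\emptyset_\pm$, where the sign is the color of a nontrivial loop missing $S$ and the disks. By (∗) applied to $S_\sigma$, such loops exist and all have the same color.

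**Lemma 3.2.** *$R/\sigma$ is well defined. Moreover $R/(\sigma\sqcup\sigma')=(R/\sigma)/\sigma'$, where on the right we ignore the circles not lying in $R/\sigma$.*

*Proof.* Only the sign needs checking. The completion is unique up to isotopy, and so are the disks once their sides are chosen. Suppose a circle also bounds a disk on the other side. Then a parallel circle bounds such a disk disjoint from all the chosen ones. A nontrivial loop that misses this disk too computes both signs.

Likewise, a nontrivial loop missing $S$ and the disks for $\sigma\sqcup\sigma'$ computes both sides of the formula. ∎

Write $R'\le R$ if $R'$ is obtained from $R$ by finitely many cuts. This is a partial order. For a set $D$ of states, $|D|$ denotes its order complex.

Let $c(R)=\sum(2g_i-1)$, summed over the genera of the components, with $c(\emptyset_\pm)=0$. An inessential cut does not change the completion. An essential cut strictly lowers $c$. No cut increases genus.

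### 3.3 The complex

Let $X$ consist of pairs $[R,w]$, where $w$ assigns weights in $[0,1]$ to finitely many disjoint cuttable circles of $R$. A circle of weight $0$ may be forgotten. If $w(a)=1$, we identify $[R,w]$ with $[R/a,w']$, where $w'$ keeps the weights of the circles lying in $R/a$.

By Lemma 3.2, $X$ is a CW complex with one open cube $(0,1)^\sigma$ for each pair $(R,\sigma)$. The involution permutes the cells freely. A downward closed set $D$ of states determines a subcomplex $X(D)$. The states of genus at most $g$ determine $X_g$.

For $x=[R,w]$, put
$$\mu_x(R')=\text{length of }\bigl\{s\in(0,1): R/\{a:w(a)>s\}=R'\bigr\}.$$
This defines a continuous odd map $\mu\colon X(D)\to|D|$. If all weights are less than $1$, then $\mu_x(R)>0$.

**Lemma 3.3.** *If $D\subset D'$ are invariant and downward closed, then*
$$\gamma(X(D'))\le\gamma(X(D))+\gamma(|D'\setminus D|).$$

*Proof.* Work on a finite invariant subcomplex. Take odd nowhere zero maps $f_1$ on its part in $X(D)$ and $f_2$ on the relevant finite part of $|D'\setminus D|$. Extend $f_1$ by Tietze's theorem and antisymmetrize.

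The function $\lambda(x)=\mu_x(D'\setminus D)$ is positive off $X(D)$. Let $\bar\mu_x$ be the normalized restriction of $\mu_x$ to $D'\setminus D$. Then $x\mapsto\bigl(f_1(x),\lambda(x)f_2(\bar\mu_x)\bigr)$ is continuous, odd and nowhere zero. ∎

Let $K(R)$ be the complex whose vertices are the actual essential cuttable circles in $R$, and whose simplices are the disjoint families.

**Lemma 3.4.** *The natural map $K(R)\to\Gamma(R)$ is a homotopy equivalence.*

*Proof.* By Quillen's fiber lemma it suffices to show that the preimage of each closed simplex is contractible. Let $a_1,\dots,a_r$ be vertices of this preimage, and choose another vertex $a$ transverse to them.

Work in the closed surface obtained by adding a point at each end of $R$. If some $a_i$ meets $a$, the two bound a bigon. Choose an innermost such bigon over all $i$, say between $a$ and $a_i$. Every $a_j$ disjoint from $a_i$ misses this bigon.

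Push a parallel copy of $a_i$ across the bigon. The new circle lies in $R$ and meets $a$ fewer times. It is disjoint from $a_i$ and from every $a_j$ disjoint from $a_i$. Replacing $a_i$ by it is therefore a homotopy within the preimage. Eventually the finite subcomplex lies in the star of $a$. ∎

**Lemma 3.5.** *Let $D\subset D'$ be invariant and downward closed. Suppose every $R\in D'\setminus D$ has contractible $\Gamma(R)$, and every essential cut of such an $R$ lies in $D$. Then there is an odd retraction $X(D')\to X(D)$.*

*Proof.* Group the new cells by the pair $(R,\tau)$, where $\tau$ is the set of inessential circles of the cell. The essential cuttable circles disjoint from $\tau$ are exactly the vertices of $K=K(R/\tau)$. So the cells of one group form a block $[0,1]^\tau\times\operatorname{Cone}(K)$, where the base of the cone is the locus on which some essential weight is $1$.

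The block is attached along
$$\partial[0,1]^\tau\times\operatorname{Cone}(K)\ \cup\ [0,1]^\tau\times K.$$
The first part maps to $X(D)$ and to blocks with smaller $|\tau|$. The second part maps to $X(D)$. Since $K$ is contractible by Lemma 3.4, the block retracts onto this subspace.

Define the retraction by induction on $|\tau|$, treating $(R,\tau)$ and $(-R,\tau)$ together. ∎

## 4. The upper bound

### 4.1 Heegaard surfaces of one genus

Let $H_h$ be the set of states whose completion is a connected Heegaard surface of genus $h\ge1$.

**Lemma 4.1.** *The number $\beta(h)=\gamma(|H_h|)$ is finite.*

*Proof.* Let $\mathcal H_h$ be the space of smooth co-oriented Heegaard surfaces of genus $h$. For a finite invariant subset of $H_h$, choose cores invariantly so that $R'\le R$ implies $R'^\circ\subset R^\circ$. Since these cores have equal genus, every completion of $R^\circ$ is a completion of $R'^\circ$.

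By Lemma 3.1 and induction on skeleta, the order complex of this finite set has an odd map to $\mathcal H_h$, sending each simplex into the completions of its least element. It remains to show $\gamma(\mathcal H_h)<\infty$.

Let $h\ge2$, and embed $M$ in $\mathbb R^r$. A surface $S\in\mathcal H_h$ inherits a conformal structure. Its Weierstrass divisor $\sum m_p\,p$ is effective of degree $d=h^3-h$, varies continuously, and does not depend on orientation. Let $n(p)$ be the positive unit normal to $S$ in $M$. Assign to $S$ the functional
$$P\longmapsto\sum_p m_p\langle P(p),n(p)\rangle$$
on the finite-dimensional space of polynomial maps $\mathbb R^r\to\mathbb R^r$ of degree less than $d$. This assignment is continuous and odd. The functional is nonzero by interpolation.

If $\mathcal H_1\ne\emptyset$, then $M$ is a lens space, and $\mathcal H_1/\pm$ is homotopy equivalent to a point, $\mathbb{RP}^2$, or $\mathbb{RP}^2\times\mathbb{RP}^2$. This is [JM, Theorem 4] together with the Smale conjecture for lens spaces, for which see [HKMR, KL]. So the double cover is classified by a map to $\mathbb{RP}^4$, and $\gamma(\mathcal H_1)\le5$. ∎

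### 4.2 Surfaces that miss an incompressible surface

A *class* means an isotopy class of incompressible surfaces. Fix an enumeration of the classes. We use Waldhausen's theorems [Wa] that homotopic incompressible surfaces are isotopic, and that they cobound a product if they are disjoint. Put $m=4^{7t}$.

**Lemma 4.2.** *The classes can be given labels in $\{1,\dots,m\}$ so that distinct classes with disjoint representatives have different labels.*

*Proof.* By Jaco–Rubinstein [JR], each class has a PL least area representative of its homotopy class. It is an embedded normal surface or a double cover of an embedded one-sided normal surface. Distinct classes that can be made disjoint have disjoint least area images. In the one-sided case, pass to the boundary of a thin neighborhood. Label the class by the resulting normal coordinates modulo $4$.

Suppose two disjoint representatives $F,F'$ have the same label. Then $F\sqcup F'$ has even coordinates, so it is the boundary of a neighborhood of a normal surface $T$. If $F$ and $F'$ are not parallel, then $T=T_1\sqcup T_2$ with both components one-sided, $F=2T_1$ and $F'=2T_2$. The congruence modulo $4$ makes the coordinates of $T$ even. So $T$ is two-sided, a contradiction. ∎

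Let $I_g$ consist of $\emptyset_\pm$ and the states of genus at most $g$ whose completion misses an incompressible surface.

Given disjoint incompressible surfaces missing a completion, an innermost disk argument lets us choose any surgery disk disjoint from them. They then survive the cut with their colors unchanged. In particular $I_g$ is downward closed.

**Proposition 4.3.** $\gamma(|I_g|)\le g+2m$.

*Proof.* We count alternations of sign, as in Ky Fan's lemma [Fa].

*Sheets.* A component $\Sigma$ of a completion $S$ is an *$F$-sheet* if it lies in an embedded product $F\times[0,1]$ such that:

* the levels belong to the class $F$;
* the two ends miss $S$ and have opposite colors;
* $\Sigma$ separates the two ends.

Then $\pi_1\Sigma$ maps onto $\pi_1F$, so $\Sigma$ determines the class $F$. We also call the corresponding component of the state a sheet.

A state in $I_g$ has at most $g$ sheets, since every component has positive genus. If two classes both have sheets, a $+$ copy of one misses a $-$ copy of the other. By Lemma 4.2, at most $m$ classes have sheets.

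*Order.* If $F$ is nonseparating, pass to the infinite cyclic cover dual to $F$, and fix one of its ends as the upper end. Each lift of an $F$-sheet separates the two ends, so the lifts are linearly ordered. For such $F$, "sheet" will mean a lifted sheet.

If $F$ separates, then $\pi_1M=G_-*_{\pi_1F}G_+$ is a nontrivial amalgam, so neither factor is conjugate into the other. The two sides of an $F$-sheet have $\pi_1$-images conjugate to $G_-$ and $G_+$. Call them lower and upper. A side of one type cannot lie in a side of the other type. So the lower sides are nested, and again the $F$-sheets are linearly ordered.

Give a sheet the sign $+$ if its co-orientation points upward, and $-$ otherwise. A *run* is a maximal sequence of consecutive $F$-sheets with the same sign.

If there are finitely many runs, let $\ell_F$ be their number. Otherwise $F$ is nonseparating and the runs are periodic, with an even number $2r\ge2$ in each period. In that case put $\ell_F=2r+1$. The *level* of the state is
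$$\ell=\sum_F\ell_F\le g+m.$$

*Behavior under cuts.* A surgery on a sheet can be performed inside its product. It preserves the homology class there, and each resulting component has class $0$ or $\pm[F]$. So one resulting component is an $F$-sheet of the same sign. It lies on the same side of every other sheet as before.

Hence, for $R'\le R$, each sheet of $R$ contains a sheet of $R'$ of the same sign, and order is preserved. Thus $\ell_F(R')\ge\ell_F(R)$. If equality holds, containment gives a bijection of runs that preserves order and signs. These bijections are compatible with composition. Along a chain of constant level, every $\ell_F$ is constant.

*Positive levels.* Let $e_1,\dots,e_{g+m}$ be the standard basis of $\mathbb R^{g+m}$. We define an odd map $f_n$ on the order complex of the states of level $n\ge1$. There are two types of such states, and states of the same level but different types are incomparable.

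(i) Some class has a finite positive number of runs. Take the first such class. Let $f_n=\pm e_n$, according to the sign of its lowest run. This is locally constant and odd.

(ii) Every class with sheets has periodic runs. Take the first such class, and regard its runs as the integer points of an oriented affine line. The bijections above make these lines a bundle over the order complex, and the involution acts on this bundle. Choose an invariant section. Its displacement from a $+$ run is well defined in $\mathbb R/2\mathbb Z$, and the involution changes it by $1$. This gives an odd map $f_n$ to the unit circle in $\operatorname{span}(e_{n-1},e_n)$.

For a nonseparating class, $\ell_F\in\{0,1,3,5,\dots\}$. So if a state of type (ii) has level $n$, every comparable state of smaller level has level at most $n-2$. Therefore distinct levels in a chain use disjoint sets of coordinates.

*Level zero.* We define $f_0$ with values in a separate copy of $\mathbb R^m$, with basis $e'_1,\dots,e'_m$. If $M$ has no incompressible surface, send $\emptyset_\pm$ to $\pm e'_1$.

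Otherwise, note that no class occurs in the complement of a level zero state in both colors, because the product between the two copies would contain a sheet. Take the first class that occurs. Send the state to $\pm e'_j$, where $j$ is the label of that class and the sign is its color.

Suppose $R'\le R$ receive opposite signs. Then the two chosen classes both occur in the complement of $R'$, with opposite colors. So they are distinct and disjoint, and have different labels. Hence the linear extension $f_0$ is nowhere zero.

*Conclusion.* Write a point of $|I_g|$ as $\sum_n\lambda_nx_n$, where $x_n$ is supported on level $n$. The map $\sum_n\lambda_nf_n(x_n)$ to $\mathbb R^{g+2m}$ is continuous, odd and nowhere zero. ∎

### 4.3 Proof of Theorem B

Let $D_j$ consist of $I_g$ and the states of genus at most $g$ with $c\le j$. Then $D_0=I_g$ and $X(D_{2g})=X_g$. Proposition 4.3 and the map $\mu$ give $\gamma(X(D_0))\le g+2m$.

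Let $E_j$ be the set of states in $D_j\setminus D_{j-1}$ whose disk complex is not contractible. By Proposition 2.2, $E_j$ is empty unless $j=2h-1$ with $h\in\mathcal G$ and $h\le g$. In that case $E_j\subset H_h$.

The set $D_{j-1}\cup E_j$ is downward closed. Lemmas 3.5 and 3.3 give
$$\gamma(X(D_j))\le\gamma(X(D_{j-1}\cup E_j))\le\gamma(X(D_{j-1}))+\gamma(|E_j|).$$
Sum over $j$ and apply Lemma 4.1. ∎

## 5. From finite families to maps into $X$

Fix a metric on $M$. For a finite cube complex $Z$, let $W(Z)$ be the space of functions $q\mapsto u_q\in[0,1]$ on its cubes whose support is a chain and whose maximum is $1$. Rescaling to barycentric coordinates identifies $W(Z)$ with $Z$. It is again a cube complex of the same dimension.

In the next lemma, $P$ is $M$ or a compact polyhedron in $M$. A *standard neighborhood* is a small round ball in the first case, and a small cone neighborhood of a point in the second.

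**Lemma 5.1.** *Given $k$ and $n$, there is $n'=n'(k,n)$ such that for each $\eta>0$ there is $\varepsilon>0$ with the following property. Suppose $\dim Z\le k$, and each cube $q$ is assigned a union $A_q\subset P$ of at most $n$ sets of diameter less than $\varepsilon$. Then there are sets $B_q$, each a disjoint union of at most $n'$ standard neighborhoods of diameter less than $\eta$, such that*
$$A_q\subset\operatorname{int}B_q,\qquad B_{q'}\subset\operatorname{int}B_q\ \text{ for every proper face }q'\text{ of }q.$$

*Proof.* Any $r$ points lie in the interior of a disjoint union of at most $r$ standard neighborhoods of any prescribed small size. By the Lebesgue number lemma on $P^r$, the same holds for any $r$ sufficiently small sets.

Construct $B_q$ by induction on $\dim q$, covering $A_q$ and the sets already chosen for its at most $2k$ facets. The number of sets involved is bounded in terms of $k$ and $n$. The required sizes are fixed beforehand, in order of decreasing dimension. ∎

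If $Z$ has a free involution and $A_{-q}=A_q$, we take $B_{-q}=B_q$.

**Proposition 5.2.** *Given $k$ and $n$, there is $\varepsilon(k,n)>0$ with the following property. Let $Z$ be a finite cube complex of dimension at most $k$ with a free cubical involution. Suppose its vertices $z$ carry colored surfaces $S_z$ of genus at most $g$, with $S_{-z}=-S_z$. Suppose the surfaces at the vertices of each cube agree, colors included, outside a union of at most $n$ sets of diameter less than $\varepsilon(k,n)$. Then there is an odd map $Z\to X_g$.*

*Proof.* Lemma 5.1 gives nested ball systems $B_q$ containing the exceptional sets. Perturb $\partial B_q$ to be transverse to the common part of the surfaces at the vertices of $q$.

List the intersection circles as $a_1,\dots,a_r$, so that each bounds a disk in $\partial B_q$ whose interior contains only earlier circles. Use the same list for $-q$. Given $u\in W(Z)$, give $a_i$ the weight $ru_q-i+1$, truncated to $[0,1]$. In each list an initial segment has weight $1$, and only the next circle can have weight strictly between $0$ and $1$.

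Choose a vertex $z$ of the smallest cube in the support of $u$. Surger $S_z$, in the listed order, along the circles of weight $1$, using their disks in the spheres. Call the result $S'$.

Let $R$ be the union of the nontrivial components of $S_z$ minus these circles. If nonempty, it is a state of genus at most $g$, with completion $(S')^*$. If it is empty, give it the color of $(S')^*$. Each circle of fractional weight that lies in $R$ is cuttable, since the interior of its disk now misses $S'$. We obtain a point $[R,w]\in X_g$.

Choose $q^*$ with $u_{q^*}=1$. Then $S'$ misses $\partial B_{q^*}$, and its components inside $B_{q^*}$ are trivial. Nontrivial loops missing $S'$ can be rerouted outside $B_{q^*}$. So $[R,w]$ depends only on the colored surface outside $B_{q^*}$ and on the weights $u_q$ for $q\supseteq q^*$. In particular it does not depend on $z$.

When a weight reaches $0$ or $1$, the description of the point changes by exactly the corresponding identification in $X$. So the map $W(Z)\to X_g$ is continuous. It is odd by construction. ∎

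## 6. Sweepouts of genus $3k/4+t$

We prove Theorem C by constructing a family as in Proposition 5.2. We first build a $k$-parameter family of graphs on a 2-skeleton. We then break its transitions into elementary moves, and extend it into the 3-cells so that each parameter contributes at most one saddle.

Let $L$ be the 2-skeleton of the cell decomposition dual to the triangulation. It has $2t$ edges, and there are at most $4t$ three-cells. Each closed 3-cell $C$ is a ball. Each 2-cell borders two different 3-cells, and each edge lies on three 2-cells.

A *pattern* is a PL graph $G\subset L$ together with a coloring of $L\setminus G$ that changes across $G$. We require $G$ to miss the vertices of $L$ and to meet each closed 2-cell in a properly embedded 1-manifold. Let $\nu$ be the number of points of $G$ on the edges of $L$. These are its trivalent points, so
$$\chi(G)=-\nu/2.$$

*Constants.* Fix $k$. Put $n'=n'(k,k)$, $n=4t+4(k+1)n'$ and $\varepsilon=\varepsilon(k,n)$.

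Write each 3-cell as a collar $\partial C\times[0,1]$ together with a central ball of diameter less than $\varepsilon$. The collar coordinate $h$ is the *height*, and $h=0$ on $L$. Choose $\eta>0$ so that $A\times J$ has diameter less than $\varepsilon$ whenever $A\subset\partial C$ and $J\subset[0,1]$ have diameter less than $2\eta$.

### Step 1. A family of patterns

Triangulate $L$ finely, with vertices $v_1,\dots,v_N$ and $N>k+1$. Number them so that the vertices interior to each edge of $L$ are consecutive, in their order along that edge.

For $x\in\{\pm1\}^N$, let $P_x$ be the pattern given by the sign of the piecewise linear function with value $x_i$ at $v_i$.

Let $Y$ be the union of those faces of $[-1,1]^N$ all of whose vertices $(x_1,\dots,x_N)$ have at most $k$ sign changes. A proper face of dimension $j$ has a vertex with at least $j$ sign changes. So $\dim Y\le k$, and negation acts freely on $Y$. For every vertex $x$ of $Y$,
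$$\nu(P_x)\le k+4t,\tag{1}$$
since each of the $2t$ edges contributes at most two additional changes at its ends.

There is an odd map $S^k\to Y$. Regard $S^k$ as the unit sphere in the space of real polynomials of degree at most $k$. Send $p$ to $(\lambda p(1),\dots,\lambda p(N))$, with coordinates truncated to $[-1,1]$. A nonzero $p$ cannot have weakly alternating signs at $k+2$ points. By compactness the image lies in $Y$ for large $\lambda$.

The patterns at the vertices of a cube $q$ of $Y$ agree outside the stars of at most $k$ vertices. If the triangulation of $L$ is fine enough, Lemma 5.1 encloses these stars in nested sets $B_q=B_{-q}\subset L$. Each has at most $n'$ components, of diameter less than $\eta$. Make the frontier of $B_q$ transverse to the common pattern.

A component $\Delta$ of $B_q$ meets at most four spheres $\partial C$. It meets each of them in a disk, and that disk meets at most three 2-cells. In each 2-cell that $\Delta$ meets, its frontier is one arc or one circle.

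### Step 2. Elementary moves

To each cube $q$ we attach a finite list of moves: first all its band moves, then all its resets.

* **Band moves.** For each component $\Delta$ of $B_q$ and each 2-cell, pair off consecutive points where the common pattern crosses the frontier of $\Delta$. Leave at most one point unpaired. For each pair, reverse the color on a thin rectangle along the frontier between the two points. This removes those two crossings.

* **Resets.** For each $\Delta$, replace the pattern inside $\Delta$ by a fixed one with the same colors on the frontier. Choose it to have as few points as possible on the edges of $L$.

Use the color-reversed list for $-q$. Take the rectangles thin enough to miss the stars and the sets $B_{q'}$ for proper faces $q'$ of $q$, and to lie inside $B_{q''}$ for larger cubes $q''$. No move increases $\nu$.

When $\Delta$ is reset, the boundary of a disk $\Delta\cap\partial C$ has at most three crossings. Their number is even, so it is $0$ or $2$. Hence:

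(∗∗) *Both before and after a reset, the pattern in each disk $\Delta\cap\partial C$ consists of circles and at most one arc.*

Now take a chain of cubes, and choose an initial segment of the list of each. Suppose the whole list is chosen for some $q^*$. Start with $P_x$, where $x$ is a vertex of the smallest cube, and perform the chosen moves, smaller cubes first.

The resets of $q^*$ overwrite everything inside $B_{q^*}$. So the result depends neither on $x$ nor on the cubes below $q^*$. It satisfies (1). Lengthening one segment by one move changes the result by that move alone, or not at all if a later reset overwrites it.

### Step 3. The surfaces

Give each move $e$ a threshold $\theta_e$, and choose $\delta>0$, so that along each list the intervals $[\theta_e-\delta,\theta_e+\delta]$ are disjoint, increasing, and contained in $(0,1)$.

Choose a sign $s(e,C)=\pm1$ for each move and each 3-cell. For a band move, require *opposite* signs on the two 3-cells bordering the 2-cell that contains its rectangle. Make the same choices for $q$ and $-q$.

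Given $u\in W(Y)$, a 3-cell $C$ and a height $h$, perform the move $e$ of the cube $q$ exactly when
$$u_q>\theta_e+s(e,C)\,\delta h.\tag{2}$$
This selects initial segments as in Step 2. Restrict the resulting pattern to $\partial C$, and place it at height $h$. At height zero the selection is independent of $C$, and gives a single pattern on $L$.

Let $Z$ be the subdivision of $W(Y)$ by the grid of mesh $1/K$. Take the integer $K$ so large that $1/(K\delta)<\eta$ and $1/K$ is smaller than the gaps between the threshold intervals of each list. Perturb the thresholds, symmetrically in $q$ and $-q$, so that at each vertex $u$ of $Z$ equality in (2) occurs only at distinct heights in $(0,1)$.

For a vertex $u$ of $Z$, build a colored surface $S_u$ as follows. It is vertical between the heights at which the pattern changes. In a very short interval around each such height, insert one of two pieces:

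* for a band move or its inverse, one saddle;
* for a reset or its inverse, disks capping the old circles, then an isotopy of the arc, then disks creating the new circles.

By (∗∗), the second piece can be built over $\Delta\cap\partial C$ with no saddles. Finally, cap the circles at height $1$ by disjoint disks in the central balls. Make all choices so that $S_{-u}=-S_u$.

These are finitely many PL surfaces. Smooth them along the edges, and then at the vertices, of a common fine triangulation, making the same choice wherever two of them coincide.

**The surfaces on a cube of $Z$ agree outside $n$ sets of diameter less than $\varepsilon$.** The cube lies in the cell of $W(Y)$ given by a chain of at most $k+1$ cubes of $Y$. Let $\bar q$ be the largest of these.

Each $u_q$ varies by at most $1/K$. So for each $q$ and $C$, the heights at which equality in (2) can occur form at most one interval, of length less than $\eta$. Enlarge it slightly to an interval $J_{q,C}$ containing the inserted pieces. At heights outside these intervals the surfaces agree. At all heights they agree away from a slight enlargement of $B_{\bar q}$.

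So they differ only in the central balls and in slight enlargements of the sets $(\Delta\cap\partial C)\times J_{q,C}$, where $\Delta$ is a component of $B_{\bar q}$. There are at most $4t+4(k+1)n'=n$ such sets, each of diameter less than $\varepsilon$.

### Step 4. The genus bound

Fix a vertex $u$ of $Z$. At most $k$ cubes $q$ have $0<u_q<1$. For each of them, at most one move $e$ satisfies $|u_q-\theta_e|\le\delta$.

If $e$ is a band move, it affects only two 3-cells. Their signs are opposite, so equality in (2) holds at positive height in at most one of them. Hence $S_u$ has at most $k$ saddles.

Let $G=S_u\cap L$, and let $d$ be the number of inserted disks, including the final caps. Then
$$\chi(S_u)\ge\chi(G)-k+d=-\nu/2-k+d.$$

Every component of $S_u$ contains at least two of these disks. A component that misses $L$ has one at its lowest point and one at its highest point. A component that meets $L$ enters two different 3-cells, and has a disk at its highest point in each.

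So if $S_u$ has $b$ components and total genus $g(S_u)$, then $d\ge2b$, and
$$2b-2g(S_u)\ge-\nu/2-k+2b.$$
By (1),
$$g(S_u)\le\frac k2+\frac\nu4\le\frac{3k}4+t.$$

Proposition 5.2 now gives an odd map
$$S^k\to Y\cong Z\to X_{\lfloor3k/4\rfloor+t}.$$
This proves Theorem C and completes the proof of Theorem A. ∎
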